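\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\bU}{\mathbf U}
\newcommand{\bp}{\mathbf p}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\title[Eigenvalue crossing and inertial manifolds]{An eigenvalue crossing approach to non-existence of $C^1$ inertial manifolds for 3D Navier-Stokes}
\author{Claude}
\date{Autonomous unpublished manuscript}

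\begin{abstract}
We construct a real-analytic, time-independent force on the three-dimensional torus for which the Navier-Stokes equations have no $C^1$ inertial manifold of any dimension. The equations are not modified, and we assume neither normal hyperbolicity nor a rate of attraction.

The obstruction is a heteroclinic cycle along which infinitely many eigenvalues change order. The proof uses a complex deformation of the torus, trace inequalities for non-self-adjoint operators, and a genericity argument in which oscillatory steady forces take the place of state-dependent ones.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T^3=(\R/2\pi\Z)^3$, and let $V$ be the space of divergence-free $H^1$ vector fields on $\T^3$ with mean zero. We study the Navier-Stokes equations
\begin{equation}\label{eq:NS}
\partial_tU+U\cdot\nabla U-\nu\Delta U+\nabla\pi=f,\qquad \Div U=0,
\end{equation}
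in $V$, where $\nu>0$ and the force $f$ does not depend on time.

High frequencies in \eqref{eq:NS} are damped by viscosity. In two dimensions, the trapping arguments of Mattingly and Sinai \cite{MS} on the torus, and of Bulut and Huynh \cite{BH} on closed surfaces, use this to show that all but finitely many modes stay small. A stronger expectation, which goes back to Hopf \cite{Hopf}, is that the high modes are eventually \emph{functions} of the low ones, so that the long-time motion of a viscous fluid takes place on a manifold of finite dimension. Foias, Sell and Temam \cite{FST} made this precise. An \emph{inertial manifold} is a finite-dimensional, positively invariant, Lipschitz or $C^1$ manifold which attracts bounded sets exponentially.

Inertial manifolds of class $C^1$ exist for many parabolic equations \cite{MPS}, among them several regularizations of \eqref{eq:NS}; see \cite{KLSZ} and its references. Very recently, Ingimarson, Kukavica and Xu \cite{IKX} constructed them for the Navier-Stokes equations on the round two-sphere. In the negative direction, Mallet-Paret, Sell and Shao \cite{MPSS} found obstructions to normally hyperbolic inertial manifolds. Equations with no $C^1$ inertial manifold were given by Romanov \cite{Rom}, and equations with no Lipschitz one by Eden, Kalantarov and Zelik \cite{EKZ} and by Kostianko and Zelik \cite{KZ}. In these examples the nonlinearity is designed for the purpose. In \eqref{eq:NS} it is fixed, and only $f$ can be chosen.

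Our formulation does not depend on global regularity. Let $\Lambda\subset V$ be compact. We say that $\cM\subset V$ is \emph{invariant near $\Lambda$} if $\Lambda$ has a neighborhood $\mathcal U$ such that a solution which starts in $\cM\cap\mathcal U$ stays in $\cM$ for as long as it stays in $\mathcal U$. The main result is the following.

\begin{thm}\label{thm:main}
Let $\nu>0$. There are a real-analytic, divergence-free force $f$ of mean zero on $\T^3$ and a compact set $\Lambda\subset V$ with these properties.
\begin{enumerate}
\item[(i)] Every point of $\Lambda$ is the value at $t=0$ of a smooth solution $U:(-\infty,0]\to\Lambda$ of \eqref{eq:NS}.
\item[(ii)] No finite-dimensional $C^1$ submanifold of $V$ which contains $\Lambda$ is invariant near $\Lambda$.
\end{enumerate}
\end{thm}

By (i), a closed set which attracts bounded sets contains $\Lambda$. Hence \eqref{eq:NS} has no $C^1$ inertial manifold. The same holds for every equation which agrees with \eqref{eq:NS} near $\Lambda$, such as those obtained by cutting off the nonlinearity outside a large ball. Our proof uses the third dimension and the continuity of tangent spaces. It does not settle the case of the two-dimensional torus, and it does not exclude manifolds which are only Lipschitz.

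As in \cite{Rom}, we compare the spectra at two equilibria $A$ and $B$. The force does not depend on $x_3$, so the linearized equation splits according to the vertical frequency $k$. We join $A$ and $B$ by a heteroclinic cycle. For a generic force the cycle matches the $j$-th eigenvalue of frequency $k$ at $A$ with the $j$-th at $B$, and an invariant manifold selects finitely many pairs $(k,j)$. Suppose that a selected eigenvalue and an unselected one, of neighboring frequencies, change order along a connection. Nearby orbits which depend weakly on $x_3$ couple the two, and the tangent space then turns towards the unselected mode. This contradicts continuity. An infinite chain of crossings therefore rules out every dimension. The chain plays the role of the shift in \cite{EKZ}.

There are two main difficulties. First, the eigenvalues near $k^2$ must move by a large multiple of $k$ between $A$ and $B$, for all large $k$. We use the vertical velocity, which is a passive scalar. We make it nearly constant on a large set at $A$ and on a small set at $B$, and strongly sheared elsewhere. A complex deformation in the spirit of \cite{AC,DSZ} shows that the sheared region carries few eigenvalues near $k^2$.

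Second, we need infinitely many non-degeneracy conditions along the cycle. These are usually obtained by perturbing the nonlinearity, as in \cite{BJR}, whereas a steady force acts in the same way at all points of an orbit. We show that high-order variations in an oscillatory direction recover the effect of state-dependent forces. The idea of generating new directions through the nonlinear term is familiar from control theory \cite{AS}.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} fixes notation and reduces Theorem \ref{thm:main} to four propositions. The geometric argument is in Section \ref{sec:geom}, the chain of crossings is built in Section \ref{sec:cross}, and genericity is proved in Section \ref{sec:gen}. The appendices construct the cycle and an unstable jet.

\section{Notation and preliminaries}\label{sec:prelim}

By scaling we may take $\nu=1$. We write $x=(x_1,x_2)$ and $z=x_3$, and $w_h$ for the horizontal part of a field $w$. The pairing $\langle\cdot,\cdot\rangle$ is the bilinear $L^2$ pairing, $\mathbb P$ is the Leray projection, and
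\[
\cB(U,w)=\mathbb P(U\cdot\nabla w+w\cdot\nabla U),\qquad L=L_U=-\Delta+\cB(U,\cdot).
\]
The linearized equation is $\partial_tw+Lw=0$, so unstable eigenvalues have negative real part. Its adjoint is
\begin{equation}\label{eq:adj}
-\partial_tp-\Delta p-(\nabla p+\nabla p^T)U+\nabla\pi=0,\qquad\Div p=0,
\end{equation}
understood up to a spatial constant. We use backward uniqueness and analytic smoothing \cite{FT} without comment.

\subsection{Planar flows}
Let $M$ be a large integer and $\T_M=\R^2/(2\pi\Z\times2\pi M^{-1}\Z)$. A field on $\T^3$ is \emph{planar} if it is a function on $\T_M$. For a planar force, a planar field $U=(u,W)$ solves \eqref{eq:NS} exactly when $u$ solves the two-dimensional equations with force $f_h$ and
\begin{equation}\label{eq:passive}
\partial_tW-\Delta W+u\cdot\nabla W=f_3.
\end{equation}
The \emph{class} $(\iota,k)\in\Z/M\Z\times\Z$ consists of the complex divergence-free fields of mean zero whose frequencies satisfy $n_2\equiv\iota$ and $n_3=k$. If $U$ is planar, $L_U$ preserves each class. When $k=0$ it is triangular. Its diagonal entries, the \emph{horizontal} and \emph{vertical pieces}, are the two-dimensional linearization and $-\Delta+u\cdot\nabla$. They do not depend on $W$.

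Let $\sigma$ be translation by $\pi$ in $x_1$. We call a field \emph{even} if it is invariant under $\sigma$, and a frequency even if its first coordinate is even. The following is proved in Appendix \ref{app:cycle}.

\begin{prop}[The cycle]\label{prop:cycle}
For some $M$ and some even analytic force $f_h^0$, the two-dimensional equations on $\T_M$ have an invariant closed disk $D$, lying in a $C^2$ surface, with the following properties.
\begin{enumerate}
\item[(a)] Its boundary consists of saddles $u_A$ and $u_B=\sigma u_A\ne u_A$, an orbit $u(t)$ from $u_A$ to $u_B$, and the orbit $\sigma u(t)$.
\item[(b)] The eigenvalues tangent to $D$ at the saddles are $-\mu_u<0<\mu_s$, and all others have real part greater than $\mu_s$. The linearized flow on $D$ is $O(e^{|t|/2})$.
\item[(c)] The bounded solutions of the linearized and adjoint equations along $u(t)$ are the multiples of $\dot u$ and of one field $\psi$. There is an even analytic force $h_0$ with $\int\langle\psi,h_0\rangle\,dt\neq0$.
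\end{enumerate}
These properties hold for every nearby even force for which the connection persists.
\end{prop}

We work with planar forces such that $f_h$ is even and close to $f_h^0$, in the norm
\[
\|f\|_*=\sum_n|\widehat f(n)|e^{2\tau|n|/K}.
\]
The constant $\tau$ and the integer $K\gg\tau$ are chosen in Section \ref{sec:cross}. By (c), the forces for which the connection persists form an analytic hypersurface $\cF$, transverse to $h_0$.

Let $f\in\cF$. Along each orbit in $D$, equation \eqref{eq:passive} has a unique bounded solution of mean zero. The homogeneous equation contracts like $e^{-t}$, so by (b) this solution is $C^1$ in the point of $D$. We obtain an invariant $C^1$ disk $\widetilde D$ for \eqref{eq:NS}. It is bounded by equilibria $A=(u_A,W_A)$ and $B=(u_B,W_B)$ and two connections. From now on $\gamma$ denotes either connection, running from $P$ to $Q$, where $\{P,Q\}=\{A,B\}$.

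\subsection{Linear theory along a connection}\label{sec:lin}
Fix a class, or a piece of one. Let $N_P(\alpha)$ count its eigenvalues at $P$ with real part less than $\alpha$. Suppose that $\alpha$ and $\beta$ are not real parts of eigenvalues at $P$ and $Q$ respectively. Let $Y(\alpha,\beta)$ be the space of fields which, with all their derivatives, are $O(e^{-\alpha t})$ for $t\le0$ and $O(e^{-\beta t})$ for $t\ge0$. We use three standard facts about exponential dichotomies \cite[Section 7.6]{Henry}, \cite{Lin,Palmer}.
\begin{enumerate}
\item[(L1)] The operator $\partial_t+L_\gamma$ is Fredholm on $Y(\alpha,\beta)$, with index $N_P(\alpha)-N_Q(\beta)$. Its range is the annihilator of the adjoint solutions in $Y(-\alpha,-\beta)$.
\item[(L2)] If it is invertible, there is an exponential dichotomy on $\R$ relative to this weight. The projections have rank $N_P(\alpha)$, are uniformly bounded from $L^2$ to each $H^m$, and tend to the spectral projections as $t\to\pm\infty$.
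\item[(L3)] Suppose that a coefficient $U(t)$ follows finitely many successive connections, uniformly closely, and that each has such a dichotomy, with the same threshold at a common equilibrium. Then $\partial_t+L_U$ has a dichotomy, with uniform constants and nearby projections.
\end{enumerate}

Consider the following conditions on $f\in\cF$.
\begin{enumerate}
\item[(G1)] At $A$, and at $B$, all eigenvalues of $L$ are simple, and two have the same real part only if they are conjugate.
\item[(G2)] In each class and on each connection, $\partial_t+L_\gamma$ is invertible whenever $N_P(\alpha)=N_Q(\beta)$, except when the class is $(0,0)$ and this number is $1$.
\end{enumerate}
Assume both. Take differences of successive projections in (L2), and combine conjugate classes. This gives real invariant bundles $E_\ell(t)$ of dimension one or two, which we call \emph{blocks}. The lowest block of the class $(0,0)$ is the tangent plane of $\widetilde D$, and we call it \emph{central}. Every other block tends at $P$ and at $Q$ to the eigenspace of a single real part, denoted $\lambda_\ell^P$ and $\lambda_\ell^Q$. For $k=0$ this uses that $A$ and $B$ have the same spectrum, because $u_B=\sigma u_A$. Both connections match the eigenspaces at $A$ and $B$ in the same way, so one index set serves for both. The third condition is:
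\begin{enumerate}
\item[(G3)] On each connection, the numbers $\omega_\ell=\lambda_\ell^Q+(\mu_s/\mu_u)\lambda_\ell^P$, for $\ell$ not central, are distinct.
\end{enumerate}

\subsection{Crossings and the proof of the main theorem}
For any $f\in\cF$, let $\lambda^P_{k,1}\le\lambda^P_{k,2}\le\cdots$ be the real parts of the eigenvalues at $P$ in the class $(0,k)$, with multiplicity. For $k,k'>0$ we say that $(k,j)$ \emph{crosses} $(k',j')$ along $\gamma$ if
\begin{equation}\label{eq:cross}
|k-k'|=K,\qquad\lambda^P_{k,j}<\lambda^P_{k',j'},\qquad\lambda^Q_{k',j'}<\lambda^Q_{k,j}-4K^2.
\end{equation}

\begin{prop}[Eigenvalue crossing]\label{prop:cross}
There are $\tau$, $K$, a nonempty open set $\cF_0\subset\cF$, and pairs $(k_i,j_i)_{i\ge0}$ with $k_i\in K\mathbb N$ and $k_i\to\infty$, such that for all $f\in\cF_0$:
\begin{enumerate}
\item[(a)] for $P=A,B$, we have $\lambda^P_{K,1}<0$, and $\lambda^P_{k,1}>-K^2$ for all $k\in K\Z$;
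\item[(b)] $\lambda^A_{k_0,j_0}<0$, and each $(k_i,j_i)$ crosses $(k_{i+1},j_{i+1})$ along one of the connections.
\end{enumerate}
\end{prop}

Under (G1) and (G2), a pair $(k,j)$ determines a block, and determines a solution and an adjoint solution up to scalars. For a crossing \eqref{eq:cross}, let $w$ be the solution for $(k,j)$, let $p$ be the adjoint solution for $(k',j')$, and let $v$ be the solution for $(k'-k,1)$. The last condition is:
\begin{enumerate}
\item[(G4)] For each crossing in the chain, $\int_\R\langle p,\cB(v,w)\rangle\,dt\ne0$.
\end{enumerate}
The integral converges by \eqref{eq:cross} and Proposition \ref{prop:cross}(a).

\begin{prop}[Genericity]\label{prop:gen}
Conditions (G1)--(G4) hold on a residual subset of $\cF_0$.
\end{prop}

Let $V_K\subset V$ be the invariant subspace of fields with period $2\pi/M$ in $x_2$ and $2\pi/K$ in $z$. Let $\Lambda$ be the union of $\widetilde D$ with compact, backward invariant local unstable manifolds of $A$ and $B$ in $V_K$.

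\begin{prop}[Propagation]\label{prop:geom}
Let $f\in\cF_0$ satisfy (G1)--(G4). Let $\cM\supset\Lambda$ be a finite-dimensional $C^1$ submanifold of $V$ which is invariant near $\Lambda$. Then there is a finite set $\cS$ of blocks such that
\begin{equation}\label{eq:split}
T_{\gamma(t)}\cM=\bigoplus_{\ell\in\cS}E_\ell(t)
\end{equation}
on both connections. Moreover, if $(k_i,j_i)\in\cS$, then $(k_{i+1},j_{i+1})\in\cS$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $f$ by Proposition \ref{prop:gen}. Property (i) holds by the definition of $\Lambda$. Suppose that $\cM$ violates (ii). Since $\cM$ contains the local unstable manifold of $A$ in $V_K$, Proposition \ref{prop:cross}(b) gives $(k_0,j_0)\in\cS$. By Proposition \ref{prop:geom}, all the pairs $(k_i,j_i)$ belong to the finite set $\cS$. This is a contradiction.
\end{proof}

\section{Propagation along crossings}\label{sec:geom}

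In this section we prove Proposition \ref{prop:geom}. Let $d=\dim\cM$. The linearized flow maps tangent spaces of $\cM$ near $\Lambda$ into tangent spaces, and it does so bijectively by backward uniqueness.

\subsection{Splitting of the tangent spaces}
Write $T(t)=T_{\gamma(t)}\cM$. The closure of $\gamma$ is compact, so solutions in $T(t)$ grow at most like $e^{C|t|}$ as $t\to-\infty$. Solutions of vertical frequency $k$ decay forward in time at a rate at least $k^2-C$. It follows that $T(t)$ lies in a finite sum of blocks. It contains the central block, since $\widetilde D\subset\cM$.

Choose a basis of each block at $t=0$. Call a set $I$ of $d$ basis vectors \emph{admissible} if $T(0)$ projects isomorphically onto its span. Every admissible set contains both central vectors. Let $\omega(I)$ be the sum of the $\omega_\ell$ over its other elements. We claim that $\omega(I)$ is the same for all admissible $I$.

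Take points $U_n$ in the interior of $\widetilde D$ with $U_n\to\gamma(0)$. The orbit of $U_n$ spends a time $t_n\to\infty$ near $Q$ and then a time $t_n'$ near $P$, and returns to a point $U_n'\to\gamma(0)$. An orbit which approaches a saddle at distance $\delta$ from its stable curve leaves at distance $\delta^{\mu_s/\mu_u+o(1)}$ from its unstable curve. Hence $t_n'/t_n\to\mu_s/\mu_u$.

By (L3), the finitely many block projections continue to invariant projections along this segment. At both ends they converge to the projections at $\gamma(0)$. The thresholds may be taken as close to the eigenvalues as we like, so the linearized flow multiplies lengths in a non-central block $\ell$ by $\exp(-(\omega_\ell+o(1))t_n)$.

Apply these projections to a $d$-vector spanning the tangent space of $\cM$, and decompose the result according to the number of factors in each block. The tangent spaces at both ends converge to $T(0)$. So the components which correspond to admissible sets $I$ and $I'$ have comparable norms at both ends. Along the segment their ratio is multiplied by $\exp(-(\omega(I)-\omega(I')+o(1))t_n)$. This proves the claim.

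Any two admissible sets are joined by a sequence of admissible sets, each obtained from the last by exchanging one vector. By (G3), each exchange takes place within one block. Thus every admissible set has the same number $d_\ell$ of vectors in the block $\ell$. The projection of $T(0)$ to $E_\ell(0)$ then has dimension $d_\ell$. As $\sum d_\ell=d$, the space $T(0)$ is the sum of these projections.

If $d_\ell=1$ in a non-central block of dimension two, then $T_P\cM$ meets the eigenplane of a non-real eigenvalue in a line. This is impossible, since $T_P\cM$ is invariant. So \eqref{eq:split} holds. The set $\cS$ is determined by $T_A\cM$, and is therefore the same on both connections.

\subsection{The effect of a crossing}
Suppose that $(k,j)\in\cS$ crosses $(k',j')\notin\cS$ along $\gamma$, and let $v,w,p$ be as in (G4). By \eqref{eq:cross}, for some $c>0$,
\begin{equation}\label{eq:pw}
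\|p(t)\|_{L^2}\|w(t)\|_{H^1}\lesssim e^{ct}\quad(t\le0),\qquad\|p(t)\|_{L^2}\|w(t)\|_{H^1}\lesssim e^{-3K^2t}\quad(t\ge0).
\end{equation}
Since $\lambda^P_{K,1}<0$, there is a smooth family of solutions $U_s$ in the unstable manifold of $P$ in $V_K$ with $U_0=\gamma$ and $\partial_sU_s|_{s=0}=v+\bar v$. By Proposition \ref{prop:cross}(a), the linearized flow along $\gamma$ in $V_K$ grows at most at the rate $K^2$. Duhamel's formula and a bootstrap give, for small $s>0$,
\begin{equation}\label{eq:dev}
\|U_s(t)-\gamma(t)\|_{H^3}\lesssim se^{K^2\max(t,0)}\le\sqrt s\qquad\text{for }t\le t_s:=\frac{\log(1/s)}{2K^2}.
\end{equation}
In particular, $U_s(t)\in\cM$ for $t\le t_s$.

Let $\Pi(t)$ be the sum of the block projections over $\cS$. Let $\Pi_s(t)$ be the projection onto $T_{U_s(t)}\cM$ with the same kernel. Since $\cM$ is $C^1$, we have $\Pi_s-\Pi\to0$ from $L^2$ to $V$, uniformly for $t\le t_s$.

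Put $w_s=\Pi_sw$. It is a section of an invariant bundle along $U_s$, so $(\partial_t+L_{U_s})w_s$ is tangent to $\cM$. Also $\Pi w_s=w$, so $(\partial_t+L_\gamma)w_s\in\ker\Pi$. These two facts give
\[
(\partial_t+L_\gamma)w_s=-(1-\Pi_s)\cB(U_s-\gamma,w_s).
\]
Pairing with $p$ and integrating,
\[
\langle p,w_s\rangle(t_s)=-\int_{-\infty}^{t_s}\langle p,(1-\Pi_s)\cB(U_s-\gamma,w_s)\rangle\,dt.
\]
The left side is $O(s^{3/2})$ by \eqref{eq:pw}. Because $(k',j')\notin\cS$, the field $p$ annihilates the range of $\Pi$. Divide by $s$ and let $s\to0$. By \eqref{eq:pw}, \eqref{eq:dev} and dominated convergence,
\[
\int_\R\langle p,\cB(v+\bar v,w)\rangle\,dt=0.
\]
The term with $\bar v$ vanishes on integration in $z$. This contradicts (G4), and completes the proof of Proposition \ref{prop:geom}.

\section{Eigenvalue crossing}\label{sec:cross}

In this section we prove Proposition \ref{prop:cross}. We take $f_h=f_h^0$ and write $\cA_P=-\Delta+u_P\cdot\nabla$. Thus $\cA_AW_A=f_3=\cA_BW_B$.

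\subsection{The vertical force}
Fix disjoint closed strips $I_A,I_B\subset\T_M$ with $|I_A|=10^{10}|I_B|$, such that the complement of their union has measure at most $|I_B|/100$.

\begin{lem}\label{lem:profile}
There are smooth functions $\Theta_A,\Theta_B$ with $\cA_A\Theta_A=\cA_B\Theta_B$, such that $\Theta_P=0$ on $I_P$ and $\nabla\Theta_P\ne0$ almost everywhere on the other strip.
\end{lem}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ near $I_A$ and to $1$ near $I_B$. Put $a=u_B-u_A$. For smooth $\Theta_0$ supported off the strips, solve
\[
-\Delta\Theta+\Div((u_B-\chi a)\Theta)=-\Div(\Theta_0a),\qquad\int\Theta=0.
\]
This is uniquely solvable, since the kernel of the operator is spanned by a positive function and its range consists of the functions of mean zero. Then $\Theta_A=\Theta_0-\chi\Theta$ and $\Theta_B=\Theta_A+\Theta$ have the first two properties.

The function $\Theta$ is analytic inside the strips, so it remains to make it non-constant on both. By linearity we may treat them separately. Suppose that $\Theta$ is constant on $I_P$ for every $\Theta_0$. Let $\Theta_0$ tend to a point mass at a point $x_0$ just outside $I_P$ with $a(x_0)\neq0$. The limit $\Theta$ is integrable. It is analytic away from $x_0$ on a larger strip, containing $x_0$, on which $\chi$ is constant. So it is constant there, and the equation fails at $x_0$.
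\end{proof}

The instabilities come from the next lemma, which is proved in Appendix \ref{app:jet}.

\begin{lem}[A weakly unstable jet]\label{lem:jet}
There is $C_0$ such that for each $\epsilon>0$ there is a real function $J$ on $\R^2$ with the following properties. It is the convolution of a Gaussian with a test function, and $|\nabla J|\le C_0$. The linearization at $(0,0,J)$, on fields $w(X)e^{i\kappa z}$ with $w\in L^2(\R^2)$, has an eigenvalue with negative real part for $\kappa=1$. For every $\kappa>0$, its eigenvalues with negative real part are isolated and have real part at least $-\epsilon$.
\end{lem}

Fix an integer $b\ge C_0+100$, take $\epsilon=1/(4b^2)$, and set $J_b(X)=bJ(bX)$. Choose distinct interior points $x^1,x^2\in I_A$ where $\nabla\Theta_B\ne0$, and an interior point $x^3\in I_B$ where $\nabla\Theta_A\ne0$. Let $\mathcal J$ be the periodization of
\[
J(K(x-x^1))+J_b(K(x-x^2))+J(K(x-x^3)).
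\]
We call a jet \emph{active at $P$} if its center lies in $I_P$. We will choose $\tau$ large, then $S$, and finally $K$. Below, $o(1)$ refers to $K\to\infty$, and is uniform in the vertical frequency.

Let $\Theta_P^K$ be the truncation of $\Theta_P$ to frequencies $|n|\le K$. Define $W_A$, of mean zero, by $W_A/K=KS\Theta_A^K+\mathcal J+\text{const}$, and put $f_3=\cA_AW_A$. We claim that
\begin{equation}\label{eq:W}
W_P/K=KS\Theta_P^K+\mathcal J+c_P+r_P,\qquad\|r_P\|_*=o(1),\qquad P=A,B,
\end{equation}
with constants $c_P$. Indeed,
\[
\cA_Br_B=\Div((u_A-u_B)\mathcal J)+KS(\cA_A\Theta_A^K-\cA_B\Theta_B^K).
\]
The last term is $O(K^{-\infty})$ in $\|\cdot\|_*$, because the $\Theta_P$ are smooth and the $u_P$ are analytic. Since $|\widehat{\mathcal J}(n)|\lesssim K^{-2}e^{-c|n|^2/K^2}$, applying $\Delta^{-1}$ to the first term gives a function of norm $O(1/K)$. Finally, $-\Delta^{-1}\cA_B$ is an invertible compact perturbation of the identity on mean-zero functions with summable Fourier coefficients. Its conjugates by the weights $e^{2\tau|n|/K}$ converge to it in norm. This proves \eqref{eq:W}.

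We will use only \eqref{eq:W} and bounds on $\|u_P\|_*+\|\nabla u_P\|_*$. These persist on a neighborhood $\cF_0$ of $(f_h^0,f_3)$ in $\cF$.

For the rest of the section we dilate all three coordinates by $K$, and divide velocities by $K$ and $L$ by $K^2$. We write $X=Kx$. The vertical frequency $Kk$ becomes $k$, and $K$ is replaced by $1$ in \eqref{eq:cross} and in Proposition \ref{prop:cross}.

\subsection{Complex deformation}
Fix $P$ and $k\ge1$. The pressure in the linearized equation solves
\[
(k^2-\Delta)\pi=2ik\nabla W\cdot w_h+2\sum_{i,j\le2}\partial_j(w_i\partial_iu_j),
\]
where $\Delta$ is now horizontal. So $w_h$ satisfies a closed equation with no constraint, and $w_3=(i/k)\Div w_h$.

Put $G(X)=S(\nabla\Theta_P)(X/K)$ and
\[
Z=\frac{\tau G}{\sqrt{1+|G|^2}},\qquad\Gamma=\frac{|G|^2}{\sqrt{1+|G|^2}}.
\]
Then $|Z|\le\tau$ and $\nabla Z=O(1/K)$. For real $\eta$, pull back the equation for $w_h$ by $X\mapsto X+\eta Z(X)$, component by component. The coefficients are analytic, so the resulting operators extend to a holomorphic family for $|\eta|<3/2$, with domain $H^2$ and compact resolvent. They are similar to one another for real $\eta$. Hence their eigenvalues and multiplicities do not depend on $\eta$. This is the argument of \cite{AC}.

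Take $\eta=-i$ and restore the third component. We obtain a sectorial operator $\widetilde L$ on the closed subspace $\mathcal H\subset L^2$ of fields whose deformed divergence vanishes. We subtract $ikc_P$ from it, which does not change real parts. Let $\Upsilon$ be the sum of the moduli of the gradients of the active jets.

\begin{lem}\label{lem:form}
If $\tau\ge4$ and $S$ is large, then for $w\in\mathcal H\cap H^2$,
\begin{equation}\label{eq:form}
\re\langle(\widetilde L-k^2)w,\bar w\rangle\ge(1-o(1))\|\nabla w\|_2^2+\int\Big(k\Gamma-o(1)k-\frac1\tau-\Upsilon\Big)|w|^2.
\end{equation}
\end{lem}

\begin{proof}
The deformed derivatives differ from the usual ones by operators with $O(1/K)$ coefficients, and the horizontal velocity is $O(1/K)$. The pressure satisfies $\|\nabla\pi\|_2+k\|\pi\|_2\lesssim\|w\|_2$. As $w\in\mathcal H$, its contribution is $o(1)\|w\|_2^2$.

Apart from the jets, \eqref{eq:W} gives
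\[
\re\big(ikW(X-iZ)\big)=k(\tau\Gamma+o(1)),\qquad|\nabla W(X-iZ)|\le|G|+o(1).
\]
By considering $|G|\le1$ and $|G|\ge1$ separately, we see that $\frac12\tau\Gamma-|G|\ge-1/\tau$. An inactive jet contributes at most $Ck$ times a Gaussian, with $C$ independent of $S$. Near its center $\Gamma\gtrsim S$, so this is at most $k\Gamma+o(1)k$ for large $S$. Finally, $Z=0$ within distance $cK$ of an active jet, so these jets contribute at most $\Upsilon+o(1)k$.
\end{proof}

\subsection{Counting eigenvalues}
Write $\lambda^P_{k,j}=k^2+ks^P_{k,j}$, and put $\fn_P=kK^2|I_P|/(4\pi)$.

\begin{lem}\label{lem:count}
For suitable $\tau,S,K$, for all $k\ge1$, and for $10^{-14}\le s\le10^9$,
\[
\frac{s\,\fn_P}{200}\le\#\{j:s^P_{k,j}\le s\}\le11s\,\fn_P.
\]
\end{lem}

\begin{proof}
Let $10^{-9}\le T\le10^{16}$ and $t=T/k$. Let $\cE=e^{-t(\widetilde L-k^2)}$, extended by zero on $\mathcal H^\perp$. The trace inequalities used below can be found in \cite{Simon}.

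Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of the Schr\"odinger form on the right of \eqref{eq:form}, acting on $\C^3$-valued functions. The formula for the evolution of volumes shows that the product of the first $n$ singular values of $\cE$ is at most $e^{-t(\mu_1+\dots+\mu_n)}$. Hence $\|\cE\|_1\le\sum e^{-t\mu_j}$. By the Golden-Thompson inequality,
\[
\|\cE\|_1\le(3+o(1))\frac{e^{T/\tau}}{4\pi t}\int e^{-T\Gamma+t\Upsilon}\,dX\le\frac{3.2\,\fn_P}T.
\]
In the last step we first take $\tau$ large. We then take $S$ large, using that $\{\nabla\Theta_P=0\}$ has measure at most $1.01|I_P|$. The jets change the integral by $o(K^2)$.

For a lower bound, let $\chi=\chi(X/K)$ be a cutoff with values in $[0,1]$, supported in the interior of $I_P$ and away from the centers of the jets. Put $\mathcal Q=\chi\,1_{[0,Ck]}(-\Delta)\,\chi$. Then $\Tr\mathcal Q\cE$ is the sum of $\langle\cE\chi e,\chi\bar e\rangle$ over normalized plane waves $e$, with frequencies $|\xi|^2\le Ck$ and three orthogonal polarizations.

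There is no deformation on the support of $\chi$, and there $W-c_P$ and $\nabla W$ are $o(1)$. For the polarization parallel to $(\xi,k)$, the field $\chi e$ is within $o(1)$ of a gradient with the same support, and this gradient is orthogonal to $\mathcal H$. For each of the other two, $\chi e$ is within $o(1)$ of a curl $\varphi\in\mathcal H$ with the same support, and $\|(\widetilde L-k^2-|\xi|^2)\varphi\|_2=o(1)k$. The semigroup is uniformly bounded up to time $t$ by \eqref{eq:form}, so $\cE\varphi=e^{-t|\xi|^2}\varphi+o(1)$. If $C$ is large and $\chi=1$ on most of $I_P$, summing gives $|\Tr\mathcal Q\cE|\ge1.9\,\fn_P/T$. Since $\|2\mathcal Q-1\|\le1$,
\[
|\Tr\cE|\ge2|\Tr\mathcal Q\cE|-\|\cE\|_1\ge\frac{\fn_P}{2T}.
\]

Lidskii's theorem and Weyl's inequality now yield
\[
\frac1{2T}\le\Phi(T):=\frac1{\fn_P}\sum_je^{-Ts^P_{k,j}}\le\frac4T.
\]
The upper bound of the lemma follows by taking $T=1/s$. For the lower bound, take $T=8/s$. The terms with $s^P_{k,j}>s$ contribute at most $e^{-4}\Phi(T/2)\le0.15/T$. By the Cauchy-Schwarz inequality, the number of remaining terms is at least $\fn_P(0.35/T)^2/\Phi(2T)\ge s\,\fn_P/200$.
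\end{proof}

\subsection{The unstable spectrum}

\begin{lem}\label{lem:unstable}
For large $K$, we have $\lambda^P_{k,1}>-1$ for all $k\in\Z$. Moreover, $\lambda^A_{1,1}$, $\lambda^B_{1,1}$ and $\lambda^A_{b,1}$ are negative, and $\lambda^B_{b,1}\ge b^2-C_0-1$.
\end{lem}

\begin{proof}
The last bound follows from \eqref{eq:form}, and so does the first for all but boundedly many $k$. For $k=0$ we have $\lambda^P_{0,1}=-\mu_u/K^2$. So fix $k\ge1$.

Suppose that $K\to\infty$, $\re\lambda\le0$, $\|w\|_2=1$ and $(\widetilde L-\lambda)w\to0$. By \eqref{eq:form}, $w$ is bounded in $H^1$ and $\int\Upsilon|w|^2\ge1/2$. Center coordinates at a suitable active jet. Along a subsequence, $w$ converges locally to a nonzero element of $H^1(\R^2)$, and the pressure converges weakly. Testing the equation shows that $\lambda$ stays bounded. Any limit of $\lambda$ is then an eigenvalue of that jet.

Lemma \ref{lem:jet} and scaling now give $\lambda^P_{k,1}\ge-1/4-o(1)$. Next, let $\lambda_0$ be an unstable eigenvalue of an active jet. The same argument bounds the resolvent of $\widetilde L$, uniformly in $K$, on a small circle around $\lambda_0$. Cutting off the horizontal part of the eigenfunction at radius $\sqrt K$ gives $w\in\mathcal H$ with $\|(\widetilde L-\lambda_0)w\|_2=o(1)\|w\|_2$. By the maximum principle, the circle encloses an eigenvalue. We apply this to $J$ with $k=1$, and to $J_b$ with $k=b$.
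\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
Part (a) is contained in Lemma \ref{lem:unstable}. For $a\in\{10^{-4},10,10^5\}$, let $[k,a]$ denote the pair $(k,j)$ with $j=\lfloor11a\,\fn_B\rfloor+1$. Since $\fn_A=10^{10}\fn_B$, Lemma \ref{lem:count} gives
\[
0<s^A_{k,j}\le0.03,\qquad a<s^B_{k,j}\le3000a.
\]
By these bounds and Lemma \ref{lem:unstable}, the unstable pair $(b,1)$ crosses $[b-1,10^{-4}]$ from $A$ to $B$. For each $k\ge b-1$ they also give the following crossings:
\begin{itemize}
\item $[k,10^{-4}]$ crosses $[k-1,10^5]$ from $B$ to $A$;
\item $[k-1,10^5]$ crosses $[k,10]$ from $A$ to $B$;
\item $[k,10]$ crosses $[k+1,10^{-4}]$ from $A$ to $B$.
\end{itemize}
In each case both differences of real parts in \eqref{eq:cross} exceed $k$. Repeating these three steps produces the chain.
\end{proof}

\section{Genericity}\label{sec:gen}

In this section we prove Proposition \ref{prop:gen}. Conditions (G1)--(G4) are countable lists of open conditions, each involving finitely many eigenvalues. By Baire's theorem, it is enough to show that none of them can fail throughout an open set on which the preceding conditions that it needs hold.

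\subsection{Oscillatory variations}
We use several objects which depend analytically on $f$ in an open subset of $\cF$. They are the equilibria and connections, solutions of linearized and adjoint equations in given spaces $Y(\alpha,\beta)$, and bases $E$ of spectral subspaces together with the matrices $\Xi$ such that $LE=E\Xi$. We shrink the open set so that all kernels have constant dimension, and normalize by pairing with finitely many fixed smooth fields. Each object then solves a problem whose linearization is Fredholm and injective. We call these families \emph{regular}. We use the same word for their pairings, and for linear combinations whose coefficients are analytic functions of regular scalars.

Fix a rational direction, and let $\xi\in\Z\times M\Z$ tend to infinity in this direction. Put $N=|\xi|$ and $\theta=\xi\cdot x$. Use horizontal coordinates in which $\xi=(N,0)$. The subscripts $1,2$ on fields and derivatives will refer to these coordinates. Consider
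\[
f(\zeta)=f+\zeta N^4e^{i\theta}e_*+\mu(\zeta)h_0,
\]
where $\mu(\zeta)$ keeps $f(\zeta)$ in the complexification of $\cF$. In a \emph{horizontal variation}, $e_*=e_2$ and $\xi$ is even. In a \emph{vertical variation}, $e_*=e_3$.

\begin{lem}\label{lem:wkb}
For $j\ge1$, the coefficient of $\zeta^j$ in a regular scalar, and in $\mu$, is $O(N^{-\infty})$. In a regular field it is $e^{ij\theta}$ times an amplitude with an asymptotic expansion in decreasing powers of $N$. The expansion is found by formal substitution in the equation, and it holds in the weighted space of the field.
\end{lem}

\begin{proof}
We use induction on $j$. The source for the $j$-th coefficient is $e^{ij\theta}$ times such an expansion. On these functions $-\Delta$ has the leading symbol $j^2N^2$, and all other terms are of lower order. So the equation, with its pressure, can be solved formally to any order. The terms are differential polynomials in the fields at $\zeta=0$, and so they obey the weights. Subtract a truncation of the formal solution. The remainder and the unknown scalars solve the injective Fredholm problem, with data and normalizations as small as any given power of $1/N$.
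\end{proof}

In particular, a fixed Fourier coefficient of a regular field varies by $O(N^{-\infty})$.

Let $w$ be a linearized solution, or an eigenvector, of vertical frequency $k$. Under a vertical variation, its first coefficient is $-\mathbb P(e^{i\theta}(ikw+iNw_1e_3))$ to leading order. Hence
\begin{equation}\label{eq:vert}
\partial_\zeta w_h=e^{i\theta}\big(ikR_\xi w_h+O(1/N)\big),\qquad R_\xi(w_1,w_2)=(w_1,-w_2).
\end{equation}
Similarly, if an adjoint field $p$ has vertical frequency $-k$ and $p_3=0$ at some time, then $\partial_\zeta p_2=e^{i\theta}(-ikp_2+O(1/N))$ at that time. Below, $e$ denotes a horizontal unit vector, and we omit the factors $e^{\pm ikz}$.

\begin{lem}\label{lem:nondeg}
Let $w$ and $p$ be nonzero regular families as above, with $k\ne0$. For an open dense set of $(f,e)$, the function $w(0)\cdot e^\perp$ is not a multiple of $\dot\gamma(0)\cdot e^\perp$, and $p(0)\cdot e$ is not constant.
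\end{lem}

\begin{proof}
By analyticity we only need to exclude failure for all $(f,e)$. In the first case, take a vertical variation with $\xi$ parallel to $e$. By \eqref{eq:vert}, the functions $e^{i\theta}(w(0)\cdot e^\perp+o(1))$ lie on a fixed line. So $w(0)\cdot e^\perp=0$ for all rational directions, and $w=0$. In the second case $p_h(0)$ is constant, and hence $p_3(0)=0$. The variation of $p_2(0)$ is constant too. This forces $p_2(0)=0$ in every rational frame, and so $p=0$.
\end{proof}

\begin{lem}\label{lem:scalar}
Let $\vartheta_i$ and $\varphi_i$ be finitely many regular solutions of the vertical pieces and of their adjoints, along one orbit. Suppose that at $t=0$ the $\vartheta_i$ are linearly independent and the $\varphi_i$ are nonzero. Then $\sum\nabla\vartheta_i\wedge\nabla\varphi_i$ cannot vanish at $t=0$ for all $f$ in an open set.
\end{lem}

\begin{proof}
Under a horizontal variation, the first coefficients of $\vartheta_i$ and $\varphi_i$ are $-e^{i\theta}\partial_2\vartheta_i$ and $e^{i\theta}\partial_2\varphi_i$ to leading order. Varying the identity gives $\sum\partial_2\vartheta_i\partial_2\varphi_i=0$. Varying repeatedly, and differentiating in space, gives $\sum\partial_2^a\vartheta_i\,\partial_2^c\varphi_i=0$ for all $a,c\ge1$. By continuity this holds with $\partial_2$ replaced by any $\partial_e$. Take $e$ of irrational slope. By analyticity and the density of lines, $\sum\partial_e\vartheta_i(x')\partial_e\varphi_i(x)=0$ for all $x,x'$. This is impossible, since $\partial_e$ is injective on functions of mean zero.
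\end{proof}

\subsection{From steady forces to state-dependent forces}
We collect a solution and its linearizations into one field,
\[
\bU=U+\sum_i\varepsilon_iw_i\quad(\varepsilon_i\varepsilon_j=0)\qquad\text{or}\qquad\bU=U+\varepsilon_1v+\varepsilon_2w+\varepsilon_1\varepsilon_2y\quad(\varepsilon_i^2=0).
\]
It solves \eqref{eq:NS} with values in a commutative algebra $\mathbb A$. Here $U$ is a connection or an equilibrium, and in the latter case the $w_i$ are eigenvectors times exponentials in time. Let $\bp$ solve \eqref{eq:adj} along $\bU$, with values in the dual module $\mathbb A^*$.

We assume that all components are regular, that each lies in a single class, and that dual components lie in opposite classes. Along a connection we also assume that the weights make all the products which occur below decay exponentially. For an $\mathbb A^*$-valued function $F(t,z)$, let $\cI[F]$ be the integral of $F$, evaluated at $1\in\mathbb A$. We integrate over $z$ and $t$ along a connection, and over $z$ at $t=0$ at an equilibrium. Given several pairs $(\bU,\bp)$, we add these integrals. Hats denote Fourier coefficients in $x$.

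We call such a collection a \emph{relation} if, for all $f$ in an open set,
\begin{equation}\label{eq:rel}
\cI[\widehat\bp(n)\cdot e]=0\qquad\text{for all even }n\ne0\text{ and all }e.
\end{equation}
The field $q=\bp(1)$ is planar and divergence-free. So \eqref{eq:rel} says that its integral annihilates all even horizontal planar forces.

\begin{lem}\label{lem:key}
Let $X$ be a smooth function of finitely many Fourier coefficients of $U\cdot e^\perp$, extended to $\bU$ by Taylor's formula. For any relation and any $n\ne0$,
\begin{equation}\label{eq:key}
\cI\big[\big(X(\bU)+(-1)^{n_1}X(\sigma\bU)\big)\,\widehat\bp(n)\cdot e\big]=0.
\end{equation}
\end{lem}

\begin{proof}
By approximation in $C^2$, it suffices to show that
\begin{equation}\label{eq:mono}
\cI[X\,\widehat\bp(n)\cdot e]=0,\qquad X=\prod_{i=1}^r\widehat\bU(m_i)\cdot e^\perp,
\end{equation}
whenever $n\ne0$ and $n+\sum m_i$ is even. The case $r=0$ is \eqref{eq:rel}. Assume \eqref{eq:mono} for some $r$, for all $e$ and $f$. Let $e$ have rational slope, and take a horizontal variation with $e_2=e$. The error terms below refer to the amplitude of each coefficient in $\zeta$.

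The formal solution of \eqref{eq:NS} has $\bU_3=O(1)$, pressure $O(N)$, and
\[
\bU_1=\sum_{j\ge0}(\zeta e^{i\theta})^ja_j+O(1/N),\qquad\bU_2=N^2\zeta e^{i\theta}+N\sum_{j\ge1}(\zeta e^{i\theta})^jb_j+O(1).
\]
Write $a=a_0$, which is $\bU_1$ at $\zeta=0$, and put $b_0=0$. For $j\ge1$, incompressibility and the second momentum equation give
\[
ija_j=-\partial_2b_j,\qquad-j^2b_j=ia_{j-1}+\partial_2b_{j-1}.
\]
Thus $b_1=-ia$ and $a_1=\partial_2a$, and $a_j=b_j=0$ for $j\ge2$.

In \eqref{eq:adj}, $\bp_2$ and $\bp_3$ are $O(1)$, and the coefficients of $\bp_1$ with $j\ge1$ are $O(1/N)$. Eliminating the pressure between the first two equations gives
\begin{equation}\label{eq:curl}
\partial_1^3\bp_2+\partial_1(\bU_1\partial_1\bp_2+2\bU_2\partial_2\bp_2)-\partial_2\big(\bU_2(\partial_1\bp_2+\partial_2\bp_1)\big)=O(N).
\end{equation}
Write $\bp_2=\sum(\zeta e^{i\theta})^jg_j+O(1/N)$, and let $g=g_0$ be $\bp_2$ at $\zeta=0$. The terms of order $N^3$ give $j^3g_j=(j+1)\partial_2g_{j-1}$. So $g_j$ is a positive multiple of $\partial_2^jg$.

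Let $j\ge2$, and let $l\in\Z^2$ be such that $l+\sum m_i$ is even. Take the coefficient of $\zeta^j$ in \eqref{eq:curl} at the frequency $l+j\xi$, multiply by $X$, and apply $\cI$. Some terms are linear in $\bp_2$ with a coefficient which is constant or a multiple of $N^2\zeta e^{i\theta}$. These give $O(N^{-\infty})$, by \eqref{eq:mono} for $f(\zeta)$ and Lemma \ref{lem:wkb}. The term with $\bp_1$ is $O(N)$, since $j\ge2$. What remains at order $N^2$ is
\begin{align*}
&-j^2ag_j-j(j-1)(\partial_2a)g_{j-1}+2ja\,\partial_2g_{j-1}-(j-1)\partial_2(ag_{j-1})\\
&\qquad=\frac{j^2-1}j\Big((j+1)a\,\partial_2g_{j-1}-j\,\partial_2(ag_{j-1})\Big).
\end{align*}
Put $c_n=\cI[X\,(\widehat\bU(l-n)\cdot e^\perp)\,\widehat\bp(n)\cdot e]$. Letting $N\to\infty$, we obtain
\[
(j+1)\sum_n(n\cdot e)^jc_n=j\,(l\cdot e)\sum_n(n\cdot e)^{j-1}c_n,\qquad j\ge2.
\]

The $c_n$ decay exponentially, by spatial analyticity. The identities extend to all $e$ by continuity, and we now let $e$ have irrational slope. They say that the atomic measure $\sum(n\cdot e)c_n\delta_{n\cdot e}$ has the same moments as a multiple of the image of $t\,dt$, $0\le t\le1$, under $t\mapsto t\,l\cdot e$. Measures with exponential tails are determined by their moments. The second measure has no atoms away from $0$, so $c_n=0$ for $n\ne0$. By continuity in $e$, this proves \eqref{eq:mono} for $r+1$.
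\end{proof}

If $e$ has irrational slope, a planar horizontal velocity $u$ is determined by $u\cdot e^\perp$. Finitely many Fourier coefficients of $u\cdot e^\perp$ then embed the disk $D$, so $X$ can be localized near any point of the cycle.

\subsection{The equilibria}
Eigenvalues with $k=0$ are the same at $A$ and $B$, and do not depend on $f_3$. We always compute them at $A$ with $f_3=0$, where the two pieces decouple.

\begin{lem}\label{lem:eig}
Let $w_i$ be a nonempty finite family of regular eigenvectors, each lying in one class or piece, and linearly independent at each equilibrium. Let $p_i$ be nonzero regular adjoint eigenvectors for the same eigenvalues, in the dual classes or pieces. Let $\delta U_i$ be the variation of the equilibrium to which $w_i$ belongs. Then
\[
\sum_i\langle p_i,\cB(\delta U_i,w_i)\rangle=0
\]
cannot hold for all $f$ in an open set and all $\delta f$ tangent to $\cF$.
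\end{lem}

\begin{proof}
At each equilibrium, solve $L^*q+\sum\cB(\cdot,w_i)^*p_i=0$ in the class $(0,0)$. Since $L\,\delta U=\delta f$, the sum of the fields $q$ annihilates the horizontal vectors tangent to $\cF$. After adjoining a pair $(\gamma,c\psi)$, we have a relation.

In \eqref{eq:key}, take $X$ bounded, with prescribed value and differential at $u_A$, and shrink its support. The contribution of $\gamma$ tends to zero. First take $X(u_A)=0$. For each $n\neq0$, we find that the matrix
\[
F(x)=\sum_{i\text{ at }A}\widehat p_i(n)_h\otimes w_i(x)_h+(-1)^{n_1}\sum_{i\text{ at }B}\widehat p_i(n)_h\otimes(\sigma w_i)(x)_h
\]
satisfies $e\cdot Fe^\perp=0$ for all $e$. So it is a multiple of the identity.

Let $F_r$ be the same sum with the factors $k_i^r$ inserted. By \eqref{eq:vert} with even $\xi$, the matrix $F_1R_\xi$ is a multiple of the identity for every rational direction. Hence $F_1=0$. Further vertical variations give $F_r=0$ for all $r\ge1$. A variation with odd $\xi$ changes the sign of the terms at $B$. So for each equilibrium and each $k\ne0$ the corresponding part of $F$ vanishes. By linear independence, the horizontal parts of the corresponding $p_i$ are constant. By Lemma \ref{lem:nondeg}, there are no terms with $k\ne0$.

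For $k=0$ the vectors $\widehat p_i(n)_h$ are parallel to $n^\perp$. So $F$ has rank at most one, and therefore vanishes. This excludes terms in the horizontal pieces.

All terms are thus vertical, say $w_i=\vartheta_ie_3$ and $p_i=\varphi_ie_3$. Taking $X(u_A)=1$ gives $q_h=0$. The equation for $q$ then says that $\sum\vartheta_i\nabla\varphi_i$ has zero curl. This contradicts Lemma \ref{lem:scalar}.
\end{proof}

We now obtain (G1). Suppose that a multiple eigenvalue persists on an open set, in a class with $k\neq0$ or in a piece. On a smaller open set its Jordan type is constant. There we can choose a nonzero regular eigenvector $w$ and adjoint eigenvector $p$ with $\langle p,w\rangle=0$. Differentiating the eigenvalue equation gives $\langle p,\cB(\delta U,w)\rangle=0$, contrary to Lemma \ref{lem:eig}.

For a simple eigenvalue we have $\delta\lambda=\langle p,\cB(\delta U,w)\rangle$, where $\langle p,w\rangle=1$. So Lemma \ref{lem:eig} excludes every persistent linear relation, with regular coefficients, among the differentials of simple eigenvalues. This rules out persistent equality of two eigenvalues, and of the real parts of two non-conjugate ones. It also gives (G3). Indeed, the differential of $\omega_\ell-\omega_{\ell'}$ is such a combination, and it contains $\delta\mu_s$ with a nonzero coefficient by (G1).

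\subsection{The connections}
Suppose that one of the conditions in (G2) fails on an open set. If $k=0$, we may take $\alpha=\beta$ and $f_3=0$ and consider a single piece, since a triangular operator with invertible diagonal entries is invertible. The index is zero, so there are nonzero regular families $w$ in the kernel and $p$ in the cokernel.

Put $\bU=\gamma+\varepsilon w$. We complete $p$ to $\bp$ by solving
\[
(-\partial_t+L^*)q+\cB(\cdot,w)^*p=0
\]
in the class $(0,0)$. The source decays exponentially. It is orthogonal to $\dot\gamma$, as we see by differentiating the equation for $w$ in time. So a decaying solution exists by (L1). Now differentiate the equation for $\bU$ along $\cF$ and pair with $\bp$. This gives $\int\langle q,\delta f\rangle\,dt=0$ for horizontal tangent vectors $\delta f$. After adding a multiple of the bounded adjoint solution to $q$, we have a relation.

If $k\ne0$, Lemma \ref{lem:nondeg} provides $f$, a vector $e$ of irrational slope, and $n\ne0$ such that
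\begin{equation}\label{eq:good}
\widehat p(0,n)\cdot e\ne0,\qquad w(0)\cdot e^\perp\notin\C\,\dot\gamma(0)\cdot e^\perp.
\end{equation}
The same holds in a horizontal piece, because $\dot\gamma$ belongs to $Y(\alpha,\alpha)$ only in the case excepted in (G2). Choose $X_0$ which vanishes on $\gamma$ near $\gamma(0)$, with $dX_0(w(0))\ne0$. Apply \eqref{eq:key} to $X=\chi X_0$, where $\chi$ is supported near $\gamma(0)$. We get
\[
\int\chi(\gamma(t))\,dX_0(w(t))\,\widehat p(t,n)\cdot e\,dt=0
\]
for all such $\chi$. This contradicts \eqref{eq:good}.

In a vertical piece, write $w=\vartheta e_3$ and $p=\varphi e_3$. Taking $X=\chi$ near any point of $\gamma$ gives $q_h=0$. So $\vartheta\nabla\varphi$ has zero curl, contrary to Lemma \ref{lem:scalar}. This proves that (G2) is generic.

Finally, suppose that an integral in (G4) vanishes on an open set. Take $\alpha$ slightly below $\lambda^P_{k',j'}$ and $\beta$ slightly above $\lambda^Q_{k',j'}$. In the class $(0,k')$, the operator $\partial_t+L$ is injective on $Y(\alpha,\beta)$, and its cokernel is spanned by $p$. Hence there is a regular solution $y\in Y(\alpha,\beta)$ of $(\partial_t+L)y+\cB(v,w)=0$. Put
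\[
\bU=\gamma+\varepsilon_1v+\varepsilon_2w+\varepsilon_1\varepsilon_2y,\qquad\bp(\varepsilon_1\varepsilon_2)=p.
\]
Place $w$ in a space whose thresholds lie slightly above its rate at $P$ and slightly below its rate at $Q$. It spans the kernel there. Do the same for $v$. By \eqref{eq:cross}, the sources in the equations for $\bp(\varepsilon_1)$ and $\bp(\varepsilon_2)$ lie in the dual spaces. Their solvability conditions are again the vanishing of the integral. The component $q=\bp(1)$ exists by differentiation in time, as before, and we obtain a relation.

By Lemma \ref{lem:nondeg}, we can arrange \eqref{eq:good} for both $v$ and $w$. Choose $X_0$ as above with $dX_0(v(0))\,dX_0(w(0))\ne0$. Then \eqref{eq:key} with $X=\chi X_0^2$ gives
\[
\int\chi(\gamma(t))\,dX_0(v(t))\,dX_0(w(t))\,\widehat p(t,n)\cdot e\,dt=0
\]
for all $\chi$ supported near $\gamma(0)$. This contradiction completes the proof of Proposition \ref{prop:gen}.

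\appendix

\section{The heteroclinic cycle}\label{app:cycle}

We prove Proposition \ref{prop:cycle} by unfolding the first instability of the Kolmogorov flow $(MR\sin Mx_2,0)$ on $\T_M$. The linear analysis is that of Meshalkin and Sinai \cite{MeS} and Yudovich \cite{Yud}, and the long-wave reduction goes back to \cite{Nep,Siv}. Put $y=Mx_2$ and $\alpha=1/M$, and divide velocities by $M$ and eigenvalues by $M^2$.

\subsection{The critical flow}
Consider a perturbation with stream function $e^{ijx_1}\sum c_ne^{iny}$, $j\ge1$. Put $\kappa=j\alpha$, $a_n=n^2+\kappa^2$ and $d_n=(a_n-1)c_n$. Then
\[
a_n\dot c_n+a_n^2c_n+\tfrac12\kappa R(d_{n-1}-d_{n+1})=0.
\]
The form $\mathfrak q=\sum a_n(a_n-1)|c_n|^2$ satisfies $\frac12\dot{\mathfrak q}+\mathfrak q=-\sum a_n|d_n|^2$. So the number of eigenvalues with $\re\lambda<1$, with multiplicity, is at most the negative index of $\mathfrak q$. This index is $0$ for $\kappa\ge1$ and $1$ for $\kappa<1$. In the latter case the eigenvalue is real.

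Put $A_n=2a_n^2/(\kappa R(a_n-1))$. Zero is an eigenvalue exactly when $-A_0/2=1/(A_1+1/(A_2+\cdots))$, that is, when
\[
R^2(1-\kappa^2)=2(1+\kappa^2)^2+\frac{\kappa^3R}{A_2+1/(A_3+\cdots)}.
\]
Every root has $R^2>2+6\kappa^2$. For $\kappa=\alpha$ there is a root with $R^2=2+6\alpha^2+O(\alpha^4)$, and we fix it. By continuity from $R=0$, the harmonics $j\ge2$ are stable for large $M$. Thus zero is a semisimple double eigenvalue, and all other eigenvalues have positive real part. We use a complex coordinate $\zeta$ on the kernel, on which $\sigma$ acts as $-1$.

\subsection{The reduced vector field}
Consider a force with curl $-r(x_1)\cos y$, where $r^2=R^2(1+\delta m(x_1))$. Write a steady velocity as $(\phi_y,v(x_1)-\alpha\partial_1\phi)$, where $\phi$ has mean zero in $y$. The $y$-average of the second momentum equation is
\[
\partial_1\big(\partial_1v+\overline{\phi_y\partial_1\phi}\big)=0,
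\]
where the bar denotes the average. The rest of the vorticity equation determines $\phi$ as a power series in $v$ and $\delta$. On any fixed set of harmonics in $x_1$, its coefficients are continuous at $\alpha=0$. At $\alpha=0$ the equation is $\phi_{yyyy}-v\phi_{yyy}=-r\cos y$, with solution $\phi=-\re(re^{iy}/(1+iv))$. The averaged equation becomes
\[
\partial_1\Big[\Big(1-\frac{r^2}{2(1+v^2)^2}\Big)\partial_1v\Big]=0.
\]
For every $\alpha$ the equation is odd in $v$, by the reflection $y\mapsto\pi-y$. Hence it has the form
\begin{equation}\label{eq:LW}
\ell v-\delta\,\partial_1(m\,\partial_1v)+\tfrac23\partial_1^2(v^3)+O(\delta^2v,\delta v^3,v^5)=0,
\end{equation}
where the coefficients of the second and third terms are correct up to $o(1)$ as $\alpha\to0$. The multiplier $\ell$ has $\ell_1=0$, and $0\ne\ell_j=o(1)$ for fixed $j\ge2$.

For even forces near the critical one, the even steady state persists and has a two-dimensional center manifold. The reduced vector field is odd. We claim that its linear part is a submersive function of the force. By \eqref{eq:LW}, the choices $m=1$, $\cos2x_1$ and $\sin2x_1$ produce the directions $\zeta$, $\bar\zeta$ and $i\bar\zeta$.

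To produce $i\zeta$, add the shear $(\cos ly,0)$ to the flow, with $l$ even. The null vector is real, $d_{-n}=(-1)^nd_n$, and $(d_{-n})$ is the left null vector. So the eigenvalue moves by a nonzero real multiple of
\[
i\sum_nd_{l-n}(a_n-l^2)c_n.
\]
For $n\ge0$, the continued fraction shows that the $d_n$ alternate in sign and have size comparable to $(\alpha R/2)^n/(n!)^2$. The terms with $0<n<l$ therefore have one sign, and the middle one is comparable to $\binom l{l/2}^2|d_l|$. The other terms sum to $O(l^2|d_l|)$. So the sum is nonzero for large $l$, which proves the claim.

Now take $m=\cos4x_1$. The force is invariant under translation by $\pi/2$ in $x_1$, and under the reflection $(x_1,y)\mapsto(-x_1,y+\pi)$. So the linear part is scalar, and we keep it zero by changing $R$ by $O(\delta^2)$. The cubic part is $c|\zeta|^2\zeta+c'\bar\zeta^3$. Up to a nonzero factor, it agrees with the cubic part of the steady bifurcation equation.

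Insert $v=\zeta e^{ix_1}+v_3e^{3ix_1}+\cdots$ in \eqref{eq:LW}. Up to relative errors $o(1)$, the third harmonic gives $\ell_3v_3=\frac32\delta\bar\zeta+6\zeta^3+\cdots$, and $v_3$ contributes $-\frac32\delta\bar v_3-2\bar\zeta^2v_3$ to the first harmonic. The coefficient of $\delta\bar\zeta^3$ is thus $(-12+o(1))/\ell_3+O(1)$. This is nonzero for large $M$. We fix such an $M$, and then a small $\delta$, so that $c'\ne0$.

\subsection{The unfolding}
Since $c'\neq0$, the cubic part is not everywhere radial. So there are linear coordinates $(\xi,\eta)$ in which $\dot\eta$ contains a term $a\xi^3$ with $a\ne0$. Fix a small $\varkappa$ with the sign of $a$. By the claim, we can choose the force so that the linear part is
\[
\dot\xi=\varkappa\eta,\qquad\dot\eta=-\epsilon^2\varkappa^{-1}\xi+\epsilon\mu\eta,
\]
while $a$ keeps its sign. Measure $\xi$, $\eta$ and $t$ in suitable constant multiples of $\epsilon$, $\epsilon^2$ and $1/\epsilon$. We obtain the symmetric Takens-Bogdanov system \cite{Carr}
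\[
\xi'=\eta+O(\epsilon),\qquad\eta'=-\xi+\xi^3+\mu\eta+O(\epsilon).
\]
For $\epsilon=\mu=0$ there is a cycle between the saddles $(\pm1,0)$. The derivative of the splitting in $\mu$ is $\int\eta^2\,dt\ne0$. So for small $\epsilon>0$ one connection persists for a suitable $\mu$, and the other is its image under $\sigma$.

Let $D$ be the region which they bound. Then (a) and (b) hold, since all our perturbations are small. Bounded solutions of the variational equation, with or without a variation of the force, are tangent to the family of center manifolds. So (c) follows from the transversal splitting, with $h_0$ the derivative of the force in $\mu$. The center manifold persists for nearby even forces and contains all nearby bounded orbits. This gives the last assertion of Proposition \ref{prop:cycle}.

\section{A weakly unstable jet}\label{app:jet}

We prove Lemma \ref{lem:jet}. Let $W$ be a real Schwartz function on $\R^2$, and restore the viscosity $\nu\ge0$. For $\re\lambda<0$, put
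\[
\mathcal R=\big(\nu(\kappa^2-\Delta)+i\kappa W-\lambda\big)^{-1}.
\]
The eigenvalue problem is $w_h=-\mathcal R\nabla\pi$ with $(\kappa^2-\Delta)\pi=2i\kappa\nabla W\cdot w_h$. Equivalently, $\pi\in H^1$ solves
\[
\pi+\mathcal K\pi=0,\qquad\mathcal K=2i\kappa(\kappa^2-\Delta)^{-1}\nabla W\cdot\mathcal R\nabla.
\]
The operator $(\kappa^2-\Delta)^{-1}\nabla W$ is compact from $L^2$ to $H^1$, and $\mathcal R^*$ is strongly continuous as $\nu\to0$. So $\mathcal K$ is compact, holomorphic in $\lambda$, and norm continuous in $W$, $\kappa>0$ and $\nu\ge0$. By analytic Fredholm theory, unstable eigenvalues are isolated and persist under small changes of these data.

For $\nu=0$ and radial $W$ and $\pi$, the equation is the system
\[
\pi'=(i\kappa W-\lambda)^2g/r,\qquad g'=\kappa^2r(i\kappa W-\lambda)^{-2}\pi.
\]
Let $W$ be the indicator function of the unit disk, as in \cite{BG}. Matching the Bessel functions $\mathrm I_0(\kappa r)$ and $\mathrm K_0(\kappa r)$ at $r=1$ gives
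\[
(i\kappa-\lambda)^2=-c^2\lambda^2,\qquad c^2=\frac{\mathrm I_1(\kappa)\mathrm K_0(\kappa)}{\mathrm I_0(\kappa)\mathrm K_1(\kappa)}>0.
\]
This has a root with $\re\lambda<0$. Solutions of the system depend continuously on bounded $W$ in $L^1$, so the root persists for a smooth $W$ of compact support. It then persists under convolution with a narrow Gaussian, and for small $\nu>0$. Dividing by $\nu$, we obtain a profile $J_0$ which is unstable with viscosity $1$.

Consider $W=mJ_0$ with $0\le m\le1$. The energy inequality excludes instability for large $\kappa$. For small $\kappa$, write
\[
w_h=-i\kappa(\kappa^2-\lambda-\Delta)^{-1}\big(Ww_h+2\nabla(\kappa^2-\Delta)^{-1}(\nabla W\cdot w_h)\big).
\]
The two convolution kernels are bounded by $C(\log(1/\kappa)+|\log|X||)$ and by $C(1+|X|)\log(1/\kappa)$, uniformly for $\re\lambda\le0$. For the second bound we use that the symbol is odd. So the right side has norm $O(\kappa\log(1/\kappa))$ on the space of functions bounded by a multiple of $1+|X|$, and $w_h=0$.

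Thus the unstable pairs $(\kappa,\lambda)$ stay bounded, with $\kappa$ bounded away from zero. The set of $m$ for which there is an instability is open and does not contain $0$. Hence it does not contain its infimum $m_*$. Take $m_n\to m_*$ in this set, with $m_nJ_0$ unstable at $\kappa_n$. By compactness, the largest growth rate over all $\kappa$ tends to zero. For large $n$, the profile $J(X)=m_n\kappa_n^{-1}J_0(X/\kappa_n)$ has the required properties.

\end{document}
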